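# A hyperbolic counterexample to the Eilenberg–Ganea conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a torsion-free word-hyperbolic group of cohomological dimension 2 and geometric dimension 3. The group is virtually special, hence linear and residually finite. It gives a finite aspherical counterexample to Wall's D(2) problem and a torsion-free group with a relation gap. It also gives a finitely presented crossed module whose cotriple cohomology vanishes in positive degrees for all $\pi_1$-module coefficients, but which is not weakly equivalent to a free crossed module over a free group.

## 1. Introduction

A basic question about any cohomology theory is whether its vanishing characterizes free objects. For groups it does, by the theorem of Stallings and Swan.

Paoli [Pa] defined a cotriple cohomology $D^*(\Phi,A)$ of a crossed module $\Phi$ with coefficients in a $\pi_1$-module $A$. For the crossed module $\Phi=(R\hookrightarrow F)$ of a free presentation $G=F/R$, her results give $\operatorname{Diff}\Phi\cong R_{ab}$ and $D^n(\Phi,A)\cong H^{n+2}(G,A)$ for $n\ge1$ [Pa, §§3, 5]. By a theorem of J. H. C. Whitehead, the free crossed modules over free groups are the fundamental crossed modules of 2-complexes. For these $\Phi$, and up to weak equivalence, the question is therefore the Eilenberg–Ganea conjecture [EG]: *every group of cohomological dimension 2 has a 2-dimensional classifying space.*

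**Theorem A.** *There is a torsion-free word-hyperbolic group $\Gamma$ with $\operatorname{cd}\Gamma=2$ that has a finite 3-dimensional $K(\Gamma,1)$ but no 2-dimensional $K(\Gamma,1)$, finite or infinite. Moreover, $\Gamma$ is virtually special.*

**Corollary B.**

1. *There is a finite aspherical 3-complex that satisfies Wall's condition D(2) and is not homotopy equivalent to any 2-complex.*
2. *The group $\Gamma$ has a finite presentation $F/R$ such that $R_{ab}$ is a free $\mathbb Z\Gamma$-module of some rank $m$, but $R$ is not the normal closure of $m$ elements.*
3. *The crossed module $\Phi=(R\hookrightarrow F)$ has $\operatorname{Diff}\Phi$ free and $D^n(\Phi,A)=0$ for all $n\geq1$ and all $A$. It is not weakly equivalent to a free crossed module over a free group.*
4. *There is a finitely presented group of cohomological dimension 2 all of whose finite-index subgroups have geometric dimension 3.*

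### Previous results

- Bestvina and Brady [BB] proved that either the Eilenberg–Ganea conjecture or Whitehead's asphericity conjecture is false. Their candidate groups are finitely generated but not finitely presented. I recall a 2026 announcement by OpenAI that such a group is indeed a counterexample, but I have not been able to consult it.
- Brady, Leary and Nucinkis [BLN] disproved the analogous statement for proper actions of groups with torsion.
- OpenAI [O] announced a counterexample to the D(2) problem in October 2026. Bartholdi, Bridson, Mikhailov and Nicholson [BBMN] then found virtually free groups with a relation gap, and deduced further D(2) counterexamples from [O]. The obstructions in these works use elements of finite order, so the complexes are not aspherical.

To my knowledge, Theorem A gives the first finitely presented counterexample to the Eilenberg–Ganea conjecture. Its proof does not depend on any of the 2026 preprints.

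### The idea

Suppose that a group $S$ has a 2-dimensional classifying space and a character $\rho$ with $H_2(S;\mathbb C_\rho)=0$. A tower argument shows that $\rho$ is trivial on every finitely presented subgroup with finite abelianization. We violate this conclusion in an infinitely generated subgroup $S\le\Gamma$.

We fix three one-relator groups and build a group $A$ containing them in two ways.

- One copy of each, called a *root*, has its twisted second homology killed in $A$.
- Further copies, called *leaves*, span the twisted second homology of $A$.

The group $\Gamma$ is the HNN extension that identifies each leaf with the root of the same type. It contains an infinite rooted tree of copies of $A$ in which each generation kills the second homology of the previous one.

The difficulty is to keep $\operatorname{cd}\Gamma=2$, since the edge groups are 2-dimensional. We arrange that the leaf relators span a free summand of the relation module of $A$, and that the root relators lie in a complement. The key input is the equality $I=I^2$ for the augmentation ideal of a perfect group.

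Several ingredients are borrowed. Towers are due to Papakyriakopoulos and, for 2-complexes, to Howie [Ho]. Proposition 3.1 is a variant of [O, Corollary 2.3] as it is quoted in [BBMN]. Lemma 4.1 uses the interplay of coprime orders that underlies [BBMN]. The commutator identity in §4 is of the kind studied by Lyndon and Wicks, and the surface in Lemma 4.3 resembles Calegari's surfaces in graphs of free groups. Killing homology by iterated amalgams goes back to Kan–Thurston and Baumslag–Dyer–Heller.

## 2. Conventions and quoted results

We use left modules and write $[u,v]=uvu^{-1}v^{-1}$. Put $\zeta=e^{\pi i/3}$, $\mu=\langle\zeta\rangle$ and $\mathcal O=\mathbb Z[\zeta]$. The ring $\mathcal O$ is a principal ideal domain.

### Models and characters

A *model* of a group $G$ is a finite $K(G,1)$, say $X$, with one vertex and dimension at most 3. Its edges give a presentation $G=F/R$ with $F$ free of some rank $n$. Its *relation module* is
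$$M=R/[R,R]=\operatorname{coker}\big(C_3(\widetilde X)\to C_2(\widetilde X)\big).$$
We write $\bar r\in M$ for the class of $r\in R$. The exact sequence $0\to M\to\mathbb ZG^n\to\mathbb ZG\to\mathbb Z\to0$ shows that $\operatorname{cd}G\le2$ if $M$ is projective. For $G\le G'$, write $M^{G'}=\mathbb ZG'\otimes_{\mathbb ZG}M$.

A *character* is a homomorphism $\rho:G\to\mu$. We also regard it as a map on $F$ and as a ring homomorphism $\mathbb ZG\to\mathcal O$. We write $H_*(G;\rho)$ for homology with coefficients in $\mathbb C$ twisted by $\rho$.

Let $d:F\to\mathcal O^n$ be the Fox derivative evaluated at $\rho$. It sends the generators to the standard basis and satisfies $d(uv)=du+\rho(u)\,dv$. It induces an $\mathcal O$-linear map
$$d:\mathcal O\otimes_{\mathbb ZG}M\to\mathcal O^n,$$
whose kernel we denote by $Z(G)$. Then $H_2(G;\rho)=\mathbb C\otimes_{\mathcal O}Z(G)$, and $H_1(G;\rho)$ is a subspace of $\mathbb C^n/\mathbb C\,d(R)$.

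### Gluing

A graph of aspherical spaces with $\pi_1$-injective edge maps is aspherical. Double mapping cylinders therefore give the following models.

**(G1)** The relation module of a free product is the direct sum of the induced relation modules of the factors. An amalgam over an infinite cyclic group has one further free summand, generated by the amalgamating relator.

**(G2)** Let $C=\langle \mathbf x\mid w\rangle$ be a finite aspherical presentation, and let $i,j:F(\mathbf x)\to F$ induce embeddings $C\to G$. The HNN extension $G'$ with new relators $e_x=t\,i(x)\,t^{-1}j(x)^{-1}$, for $x\in\mathbf x$, has a model with one new 3-cell. Its relation module is the quotient of $M^{G'}\oplus\bigoplus_x\mathbb ZG'\,\bar e_x$ by the boundary of that cell, that is, by the relation
$$t\cdot\overline{i(w)}=\overline{j(w)}+\sum_x j\Big(\frac{\partial w}{\partial x}\Big)\bar e_x .$$
The same holds for an amalgam over $C$, with $t=1$ and one induced module for each factor.

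### Hyperbolic groups

Call a group *good* if it is torsion-free, word-hyperbolic and virtually compact special. A graph of groups is *acylindrical* if, for some $\ell$, only the identity fixes a reduced path of $\ell$ edges in its Bass–Serre tree. We use the following results.

**(H1)** A finite $C'(1/6)$ presentation without proper powers or repeated relators is aspherical and defines a good group [LS, W1, A]. Greendlinger's lemma [LS, Theorem V.4.5] implies that a nonempty reduced cyclic word representing 1 either is a relator or contains one of the following:

- two disjoint subwords, each more than $5/6$ of a relator;
- three, four or five disjoint subwords, each more than half of a relator, with one more than $2/3$ of a relator;
- six disjoint subwords, each more than half of a relator.

Here relators are taken up to cyclic permutation and inversion.

**(H2)** Consider a finite acylindrical graph of good groups whose edge groups are quasiconvex in the adjacent vertex groups. Its fundamental group is good, and the vertex groups are quasiconvex in it. Hyperbolicity and quasiconvexity are proved in [BF, K2]. Virtual specialness is the quasiconvex hierarchy theorem [W2]; see also [A, Theorem 10.2].

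**(H3)** In a hyperbolic amalgam over a cyclic group, a finitely generated subgroup is quasiconvex if all its intersections with vertex stabilizers are quasiconvex in those stabilizers [K1, Theorem B].

**(H4)** Let $U,V$ be quasiconvex subgroups of a torsion-free hyperbolic group. Then $U\cap\gamma V\gamma^{-1}$ is finitely generated, and it is nontrivial for only finitely many double cosets $U\gamma V$; see [GMRS]. (A nontrivial intersection forces $U$ and $\gamma V$ to share two limit points, and hence to come within a uniformly bounded distance.)

A family of subgroups $\{L_j\}$ is *malnormal* if $L_j\cap\gamma L_l\gamma^{-1}=1$ unless $j=l$ and $\gamma\in L_j$. In a torsion-free hyperbolic group, pairwise nonconjugate maximal cyclic subgroups form a malnormal family.

Call a family of closed hyperbolic surface subgroups *separated* if $L_j\cap\gamma L_l\gamma^{-1}$ has infinite index in $L_j$ unless $j=l$ and $\gamma\in L_j$. The family may have just one member. An intersection of two such surface groups that has finite index in one has finite index in both, because infinite-index subgroups are free.

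### The standard groups

Define
$$C_0=\langle a_1,b_1,a_2,b_2,a_3,b_3\mid w_0\rangle,\qquad w_0=[a_1,b_1][a_2,b_2][a_3,b_3]^{-1},$$
$$C_p=\langle a_1,b_1,s\mid w_p\rangle,\qquad w_p=[a_1,b_1]s^{-p}\qquad(p=2,3).$$
These presentations are aspherical, and the groups are good by (H2). Give them the characters $\rho(a_i)=\rho(b_i)=1$ and $\rho(s)=\zeta^{6/p}$. Then $dw_k=0$ for $k\in\{0,2,3\}$, and $H_2(C_k;\rho)$ is spanned by $\bar w_k$.

**Lemma 2.1.** *Let $\mathcal U$ be a finite set of finitely generated infinite-index subgroups of $C_0$. There is an automorphism $\varphi$ of $C_0$, induced by an automorphism of the free group fixing $w_0$, with the following property. For all $n\ne0$ and $U,U'\in\mathcal U$, no nontrivial element of $\varphi^n(U)$ is conjugate in $C_0$ into $U'$.*

*Proof.* Represent an orientation-preserving pseudo-Anosov mapping class by a homeomorphism fixing a disc pointwise, and let $\varphi$ be the induced automorphism. By Thurston's theorem, $C_0\rtimes_\varphi\mathbb Z$ is hyperbolic. Finitely generated infinite-index subgroups of the fibre are quasiconvex in it [SS]. The projection to $\mathbb Z$ is constant on each double coset $U'\gamma U$. By (H4), the property therefore fails for only finitely many $n$. Replace $\varphi$ by a large power. ∎

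## 3. The obstruction

**Proposition 3.1.** *Suppose that $S$ has a 2-dimensional $K(S,1)$ and a character $\rho$ with $H_2(S;\rho)=0$. Then $\rho$ is trivial on every finitely presented subgroup $H\le S$ with finite abelianization.*

*Proof.* We may assume that the $K(S,1)$ is a 2-dimensional simplicial complex $Y$. Choose a finite connected simplicial complex $L$ with $\pi_1L=H$ and a simplicial map $L\to Y$ inducing the inclusion.

Consider surjective simplicial maps $f:L\to Y'$ such that $\dim Y'\le2$ and $\pi_1Y'$ has a character $\rho'$ satisfying
$$f^*\rho'=\rho|_H,\qquad H_2(Y';\rho')=0.$$
The map onto the image of $L$ in $Y$ is an example, because vanishing of $H_2$ passes to subcomplexes of a 2-complex. The number of vertices of $Y'$ is at most that of $L$. Choose an example in which this number is maximal.

Suppose that $b_1(Y')>0$, and take a connected infinite cyclic cover $\widehat Y\to Y'$. Since $H$ has finite abelianization, $f$ lifts to a map $\hat f$. The twisted boundary map $C_2(\widehat Y)\to C_1(\widehat Y)$ is a matrix over $\mathbb C[t^{\pm1}]$. Its specialization at $t=1$ is injective, so it has a nonzero maximal minor and is itself injective.

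Thus $\hat f:L\to\hat f(L)$ is another example. By maximality, the simplicial surjection $\hat f(L)\to Y'$ is bijective on vertices, hence an isomorphism. Its inverse is a section of a nontrivial connected cover, which is impossible.

So $b_1(Y')=0$. Computing the Euler characteristic with trivial and with twisted coefficients gives
$$1\le\chi(Y')=\dim H_0(Y';\rho')-\dim H_1(Y';\rho').$$
Hence $H_0(Y';\rho')\neq0$. This forces $\rho'$, and therefore $\rho|_H$, to be trivial. ∎

## 4. Building blocks

Throughout this section, $N$ is a sufficiently large integer.

**Lemma 4.1.** *There is a good group with an aspherical presentation $K=\langle x,y,t\mid r_1,r_2\rangle$ and a character $\rho(x)=\zeta^2$, $\rho(y)=-1$, $\rho(t)=1$, such that:*

1. *the normal closure $\mathcal N$ of $x^3$ and $y^2$ in $K$ is perfect;*
2. *each of the triples $(dr_1,dr_2,dx)$ and $(dr_1,dr_2,dy)$ is linearly independent over $\mathbb C$.*

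*Proof.* Put $y_*=tyt^{-1}$ and
$$r_1=xyx^{-1}y\prod_{n=N+1}^{2N}[x^{3n},y^{2n}],\qquad r_2=y_*xy_*^{-1}x^2\prod_{n=2N+1}^{3N}[x^{3n},y^{2n}].$$
Each subword $xy^{2n}x^{-1}$ with $N<n\le 3N$ occurs exactly once in the cyclic words $r_i^{\pm1}$. So pieces have length $O(N)$, while the relators have length at least $10N^2$. Thus (H1) applies.

Modulo $[\mathcal N,\mathcal N]$ we have $xyx^{-1}=y^{-1}$ and $y_*xy_*^{-1}=x^{-2}$. Consequently
$$x^3yx^{-3}=y^{-1},\qquad y_*^2xy_*^{-2}=x^4.$$
Let $X,Y$ be the classes of $x^3,y^2$ in the $K$-module $\mathcal N_{ab}$, which they generate. The first equation gives $Y=(y-1)X$, and its square gives $2Y=0$. The second gives $X=(1-x)tY$, and its cube gives $3X=0$. Thus $2X=3X=0$, so $X=Y=0$. This proves (1).

Since $d(x^3)=d(y^2)=0$, the long products do not contribute to $dr_i$. Direct calculation gives
$$dr_1=2\,dx+(\zeta^2-1)\,dy,\qquad dr_1+dr_2=2(1-\zeta^2)\,dt.$$
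This proves (2). ∎

The quotient $K/\mathcal N$ is one of the virtually free groups of [BBMN].

Next, in the free group $F(u,v)$, put
$$a=u^2,\qquad b=v^2u,\qquad c=u^2v^3,\qquad g=v^2.$$
These four elements generate $F(u,v)$ and satisfy
$$[a,b]=[u^2,v^2]=[c,g].\tag{4.1}$$
Set $W_n=u^{2n}v\,u^{2n}v^{-2}u^{-4n}v$, and define
$$R_1=u\,W_{N+1}\cdots W_{2N},\qquad R_2=v\,W_{2N+1}\cdots W_{3N},$$
$$P=\langle u,v\mid R_1,R_2\rangle,\qquad H=\langle u,v\mid uR_1,R_2\rangle.$$

**Lemma 4.2.** *These presentations are aspherical and define good groups. The group $P$ is perfect, and $H_{ab}=\mathbb Z/2$. In $P$, the elements $a,b,c$ freely generate a quasiconvex subgroup $U$, and $\langle c\rangle$ is malnormal.*

*Proof.* Each subword $v^{-1}u^{-4n}v$ with $N<n\le3N$ occurs exactly once in the cyclic relators and their inverses. So pieces have length $O(N)$, while the relators have length at least $8N^2$. Thus (H1) applies. The words $W_n$ have zero exponent sums, which gives the abelianizations.

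Let $\Theta$ be the folded graph with vertices $0,1,2$, with $v$-edges $0\to1\to2\to0$ and $u$-edges $0\to2\to0$. Its fundamental group at $0$ is
$$\langle u^2,v^2u,v^3\rangle=\langle a,b,c\rangle\le F(u,v),$$
which has rank 3. Call a reduced word *readable* if it labels a path in $\Theta$.

No $W_n$ is readable. Its first $v$ lies between two letters $u$, so it must run from 2 to 0. Then $u^{2n}v^{-2}$ leads to the vertex 1, which has no $u$-edge. Hence a readable subword of a relator has length $O(N)$, and is less than $1/12$ of that relator. Note also that a geodesic subword of a relator is at most half of it.

Suppose that a readable word $\alpha$ and a different geodesic word $\beta$ represent the same element of $P$. The cyclic reduction of $\alpha\beta^{-1}$ consists of a readable part and a geodesic part. By the bounds above, it is not a relator. Any subword that is more than half of a relator crosses one of the two junctions, so only the first alternative in (H1) is possible. Each of its two subwords then crosses exactly one junction, and so is less than $7/12$ of a relator. This is a contradiction. Thus readable words are geodesic, and $\langle a,b,c\rangle$ embeds quasiconvexly in $P$.

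Finally, suppose that a geodesic word $\beta$ represents an element outside $\langle c\rangle$ that commutes with $c$ in $P$. In the free group, the axes of $c$ and $\beta c\beta^{-1}$ have bounded overlap. For large $m$, the cyclic reduction of $c^m\beta c^{-m}\beta^{-1}$ therefore has the form $\alpha_1\beta_1\alpha_2\beta_2$. Here the $\alpha_i$ are readable and longer than every relator, and the $\beta_i$ are geodesic, possibly empty.

Any subword of a relator occurring in this cyclic word is less than $\frac1{12}+\frac12+\frac1{12}=\frac23$ of that relator. If it is more than half, it crosses one of the four junctions. This excludes every alternative in (H1). So $\langle c\rangle$ is its own centralizer and hence is malnormal. ∎

**Lemma 4.3.** *There is a good perfect group $B$ with a finite aspherical presentation, a relator $f$ of that presentation, and a homomorphism $\iota_B$ of free groups inducing an embedding $C_0\to B$, such that:*

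1. *the image $\Sigma_B$ is quasiconvex and separated;*
2. *$\overline{\iota_B(w_0)}=(\gamma_1-\gamma_2)\bar f$, where $\gamma_1\in\Sigma_B$ and $B=\langle\Sigma_B,\gamma_2\rangle$.*

*Proof.* Let $P'$ be a second copy of $P$. Put $B=P*_{c=c'}P'$, with amalgamating relator $f=c^{-1}c'$. This group is perfect, and it is good by (H2). Put $h=gg'^{-1}$ and define
$$\iota_B:(a_1,b_1,a_2,b_2,a_3,b_3)\longmapsto(c,\ h,\ ha'h^{-1},\ hb'h^{-1},\ a,\ b).$$
By (4.1), $c^{-1}[a,b]=gc^{-1}g^{-1}$, and likewise with primes. In the free group we obtain
$$\iota_B(w_0)=c\,hc^{-1}[a',b']h^{-1}[a,b]^{-1}=c\,(hfh^{-1})(gf^{-1}g^{-1})\,c^{-1}.$$
So $\iota_B$ induces a homomorphism $C_0\to B$, and $\overline{\iota_B(w_0)}=(ch-cg)\bar f$. The image and $cg$ together generate a subgroup containing $a,b,c,g,a',b',g'$, which is all of $B$. This proves (2).

The surface group $C_0$ splits as a graph of groups with vertex groups $F(a,b,c)$ and $F(a',b',c')$ and two edges. One edge identifies $c$ with $c'$. The other has stable letter $h$, which conjugates $c'^{-1}[a',b']$ to $c^{-1}[a,b]$.

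Let $T_0$ be the tree of this splitting, and let $\epsilon$ be the base edge of the Bass–Serre tree of $B$. There is an equivariant map from $T_0$ to that tree, sending the two edge representatives to $\epsilon$ and $g\epsilon$. On the edges at the first vertex it is
$$U/\langle c\rangle\ \sqcup\ U/\langle gcg^{-1}\rangle\longrightarrow P/\langle c\rangle,$$
given by $\gamma\mapsto\gamma\langle c\rangle$ on the first part and by $\gamma\mapsto\gamma g\langle c\rangle$ on the second.

We have $g\notin U$, since otherwise the perfect group $P$ would be free. So the displayed map is injective, and the same holds at the other vertex. Hence $T_0$ embeds. The kernel of $C_0\to B$ then fixes $T_0$, and it is trivial because the vertex groups embed.

The stabilizer in $\Sigma_B$ of a vertex of $T_0$ is conjugate to $U$ or to its copy in $P'$. The stabilizer of any other vertex is cyclic. Quasiconvexity follows from (H3).

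Suppose that $\Sigma_B\cap\gamma\Sigma_B\gamma^{-1}$ has finite index in $\Sigma_B$. The tree $T_0$ is the unique minimal subtree of every finite-index subgroup of $\Sigma_B$, so $\gamma$ belongs to the stabilizer $\Sigma^+$ of $T_0$. The group $\Sigma_B$ contains the full stabilizer of $\epsilon$ and has two edge orbits in $T_0$. Hence $[\Sigma^+:\Sigma_B]\le2$.

If the index were 2, some element of $\Sigma^+$ would take $\epsilon$ to $g\epsilon$. Then $g\in\Sigma^+$, so $\Sigma^+=B$. But a perfect group has no subgroup of index 2. Thus $\gamma\in\Sigma_B$. ∎

## 5. Cutting relators into standard pieces

### Attaching handles

Let $G_0$ be good, and let $\tau_j$ be finitely many nontrivial elements of $G_0$. For each $j$, take a free group $D_j$ of rank 2, and let $\delta_j$ be the commutator of its basis. *Attaching handles* means amalgamating each $D_j$ with $G_0$ along $\delta_j=\tau_j$.

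Let $T$ be the Bass–Serre tree, and let $o$ be the vertex with stabilizer $G_0$. Call the vertices outside the orbit of $o$ *handle vertices*. Since $\langle\delta_j\rangle$ is malnormal in $D_j$, only the identity fixes two distinct edges at a handle vertex. So the new group is good by (H2).

Let $V\le G_0$ be quasiconvex and contain $\tau_j$ for all $j$ in some index set $J$. By normal forms, $L=\langle V,D_j\ (j\in J)\rangle$ is the corresponding amalgam of $V$ with these $D_j$, and its tree $T_L$ embeds in $T$. The subtree $T_L$ contains all edges of $T$ at each of its handle vertices. Applying (H3) one handle at a time shows that $L$ is quasiconvex. We shall use the following observation.

**(†)** If $\gamma\in G_0$ is not conjugate in $G_0$ into any $\langle\tau_j\rangle$, then $o$ is its only fixed vertex. If such a $\gamma$ lies in a conjugate of $L$, then it is conjugate in $G_0$ into $V$.

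Indeed, $\gamma$ fixes no edge at $o$. If it preserves a translate of $T_L$, it fixes the point of that translate nearest to $o$. So the translate contains $o$.

**Lemma 5.1.** *Let $G=F/R$ be a good group with a model and a character $\rho$. Let $E\trianglelefteq F$ lie in $\ker\rho$, and let $z_1,\dots,z_m\in R\cap[E,E]$. Then $G$ is a malnormal quasiconvex subgroup of a good group $G'$ whose model is obtained by adding generators and 2-cells. The character extends by 1 on the new generators.*

*Moreover, there are homomorphisms $\iota_{ij}$ of free groups, for $1\le j\le n_i$, inducing embeddings $C_0\to G'$. With $\sigma_{ij}=\iota_{ij}(w_0)$, they have the following properties.*

1. *The images $\Sigma_{ij}$ form a separated family of quasiconvex subgroups. They meet all conjugates of $G$ trivially.*
2. *The new relation module is $M^{G'}\oplus\bigoplus_{i,\,j<n_i}\mathbb ZG'\bar\sigma_{ij}$, where the displayed cyclic summands are free. Also $\sum_{j=1}^{n_i}\bar\sigma_{ij}=\gamma_i\bar z_i$ for some $\gamma_i\in G'$.*
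3. *The image of each $\iota_{ij}$ lies in the normal closure of $E$ and the new generators.*

*Proof.* Adjoin free generators $\theta,\theta'$. Write each $z_i$ as a nonempty product of commutators $[\alpha,\beta]$ with $\alpha,\beta\in E$. Substitute $\alpha=(\alpha\theta)\theta^{-1}$ and $\beta=(\beta\theta')\theta'^{-1}$, and use
$$[uv,w]=u[v,w]u^{-1}[u,w],\qquad [u,vw]=[u,v]\,v[u,w]v^{-1}.$$
Suppressing the index $i$, we obtain $z=\prod_{j=1}^n[\alpha_j,\beta_j]$ with $n\ge4$. Each pair $\alpha_j,\beta_j$ lies in the normal closure of $E,\theta,\theta'$. It is also a basis of a free complement to a conjugate of $G$ in $G*F(\theta,\theta')$.

Adjoin one more free generator $\tau$ for each $i$, and call the resulting group $G_0$. Put
$$\tau_j=\tau[\alpha_1,\beta_1]\cdots[\alpha_j,\beta_j],$$
so that $\tau_n=\tau_0$ in $G_0$. For each $i$, attach handles $D_0,\dots,D_{n-1}$ along $\tau_0,\dots,\tau_{n-1}$, and put $D_n=D_0$. This defines $G'$.

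The subgroup $V_j=\langle\tau_{j-1},\alpha_j,\beta_j\rangle$ is free of rank 3 and contains $\tau_j$. The group $G_0$ is the free product of $V_j$, a conjugate of $G$, and a free group. Hence $\Sigma_j=\langle V_j,D_{j-1},D_j\rangle$ is quasiconvex. It has a presentation on $\alpha_j,\beta_j$ and the bases of $D_{j-1},D_j$, with the single relator
$$\sigma_j=\delta_{j-1}[\alpha_j,\beta_j]\delta_j^{-1}.$$
This defines $\iota_{ij}$ and gives (3).

No nontrivial element of $G$ is conjugate in $G_0$ into any $V_j$. By (†), the $\Sigma_j$ meet conjugates of $G$ trivially. Also by (†), an element that conjugates one nontrivial element of $G$ to another fixes $o$. Since $G$ is a free factor of $G_0$, it follows that $G$ is malnormal in $G'$.

If one of these surface groups is commensurable with a conjugate of another, their minimal subtrees agree. The subtree of $\Sigma_j$ has handle vertices of precisely the types $D_{j-1}$ and $D_j$, and these types determine $i$ and $j$. Moreover, $\Sigma_j$ is transitive on the $D_j$-vertices of its subtree and contains their full stabilizers. So it is the full stabilizer of that subtree. This proves (1).

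To construct the model, eliminate $\tau$ by writing $\tau=\delta_0$, and use the relators $f_j=\delta_j\tau_j^{-1}$ for $1\le j<n$. By (G1), their classes are a basis of a free complement to $M^{G'}$. With $f_0=1$, we have
$$\sigma_j=f_{j-1}f_j^{-1}\quad(j<n),\qquad \sigma_n=f_{n-1}\,\tau z\tau^{-1}.$$
This proves (2). ∎

**Lemma 5.2.** *Let $F$ be a finitely generated free group, let $\rho:F\to\mu$ be onto, and let $E=\ker\rho$. If $z\in E$ and $dz=0$, then modulo $[E,E]$ the element $z$ is a product of elements $y^{\pm p}$ with $p\in\{2,3\}$ and $\rho(y)=\zeta^{6/p}$.*

*Proof.* Let $\bar E$ be the quotient of $E/[E,E]$ by all these elements. It is a $\mathbb Z[\mu]$-module, and $d$ induces a module homomorphism on it. We must show that this homomorphism is injective.

The kernel of $d$ does not depend on the basis of $F$. By Nielsen moves, choose a basis $q,k_1,\dots,k_{n-1}$ in which $\rho(q)$ generates $\mu$ and $k_i\in E$. For $k\in E$,
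$$(ky)^p=k\,(yky^{-1})\cdots(y^{p-1}ky^{1-p})\,y^p .$$
So $1+q^3$ and $1+q^2+q^4$ annihilate $\bar E$. Hence so does
$$1-q+q^2=(1+q^2+q^4)-q(1+q^3).$$
Thus $\bar E$ is an $\mathcal O$-module. It is generated by the $k_i$, because $E$ is the normal closure of the $k_i$ and $q^6=(q^3)^2$. The vectors $dk_i$ are linearly independent over $\mathcal O$, so $d$ is injective on $\bar E$. ∎

## 6. Roots

**Proposition 6.1.** *For each $k\in\{0,2,3\}$ there is a good group $A_k\ge C_k$, with a model whose generators include those of $C_k$ and a character extending $\rho$, such that:*

1. *$C_k$ is quasiconvex in $A_k$, and is separated if $k=0$;*
2. *$H_1(C_k;\rho)\to H_1(A_k;\rho)$ is injective;*
3. *the relation module $M$ is free, and it has an endomorphism $\pi$ such that $\pi(\bar w_k)=0$ and $\mathcal O\otimes\pi$ restricts to the identity on $Z(A_k)$.*

Since $dw_k=0$, part (3) implies that $H_2(C_k;\rho)\to H_2(A_k;\rho)$ is zero.

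*Proof.* **Step 1: attach copies of $K$.** Adjoin a free generator $q$ to $C_k$, with $\rho(q)=-1$. Let $\mathcal V$ consist of the words
$$q,\qquad a_iq,\qquad b_iq,\qquad a_ib_iq$$
for all indices $i$ occurring in $C_k$, together with $s$ if $k\ne0$. For $\nu\in\mathcal V$, let $p(\nu)\in\{2,3\}$ be the order of $\rho(\nu)$.

In the free group, $w_k$ belongs to the normal closure of the words $\nu^{p(\nu)}$. Indeed, modulo these words, conjugation by $q$ inverts $a_i$, $b_i$ and $a_ib_i$, so $[a_i,b_i]=1$.

The subgroups $\langle\nu\rangle$ form a malnormal family in $C_k*\langle q\rangle$. They are pairwise nonconjugate by normal forms. The words involving $q$ are not proper powers, since they have $q$-exponent 1. The element $s$ fixes a unique vertex in the tree of $F(a_1,b_1)*_{[a_1,b_1]=s^p}\langle s\rangle$, so it is not a proper power either.

For each $\nu$, take a copy $K_\nu$ of $K$. Amalgamate it along $\nu=y_\nu$ if $p(\nu)=2$, and along $\nu=x_\nu$ if $p(\nu)=3$. The characters agree on the edge groups, and the resulting group $G_1=F_1/R_{(1)}$ is good by (H2).

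This group has an aspherical presentation with relators $\{w_k\}\cup\mathcal R$, where $\mathcal R$ consists of the relators of the $K_\nu$ and the amalgamating relators. Applying Lemma 4.1(2) in the coordinates of each $K_\nu$ gives:

**(∗)** No nontrivial $\mathbb C$-linear combination of the $dr$, for $r\in\mathcal R$, lies in the coordinate subspace belonging to the generators of $C_k$.

Let $E$ be the normal closure in $F_1$ of all $x_\nu^3$ and $y_\nu^2$. Then $\rho(E)=1$ and $d(E)=0$. The image of $E$ in $F_1/\langle\!\langle\mathcal R\rangle\!\rangle$ contains $w_k$, and it is perfect by Lemma 4.1(1). So we may choose
$$z\in[E,E]\quad\text{with}\quad w_kz^{-1}\in\langle\!\langle\mathcal R\rangle\!\rangle.$$
Then $z\in R_{(1)}$, and the relation module of $G_1$ is free on $\bar z$ and the classes of $\mathcal R$.

**Step 2: cut $z$ into surfaces.** Apply Lemma 5.1 to $z$ and $E$. We obtain a group $G_2$ and surface subgroups $\Sigma_j=\iota_j(C_0)$ for $1\le j\le n$. The relation module of $G_2$ is free on $\bar\sigma_1,\dots,\bar\sigma_n$ and the classes of $\mathcal R$. The element $\bar z$ lies in the span of the $\bar\sigma_j$.

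**Step 3: attach copies of $B$.** Consider the intersections
$$\Sigma_j\cap\gamma\Sigma_l\gamma^{-1}\quad(\gamma\in G_2;\ j\ne l\text{ or }\gamma\notin\Sigma_j),\qquad \Sigma_B\cap\gamma\Sigma_B\gamma^{-1}\quad(\gamma\in B\setminus\Sigma_B).$$
Pull them back to $C_0$ by $\iota_j$ and $\iota_B$ respectively. By (H4) and separatedness, they are represented up to conjugacy by a finite set $\mathcal U$ as in Lemma 2.1. Let $\varphi$ be the automorphism given by that lemma.

Define $A_k$ by amalgamating a copy $B_j$ of $B$ with $G_2$ for each $j$, using the identification $\iota_j(x)=\iota_B(\varphi(x))$ for $x\in C_0$. Extend $\rho$ trivially over the $B_j$.

Suppose that an element fixes a reduced path of three edges. Using the middle edge, write a conjugate of it as $\iota_j(x)$. The two ends of that edge show that both $x$ and $\varphi(x)$ are conjugate into members of $\mathcal U$. Hence $x=1$. By (H2), $A_k$ is good and $C_k$ is quasiconvex in it.

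Suppose that $k=0$ and that $C_0\cap\gamma C_0\gamma^{-1}$ has finite index in $C_0$. No nontrivial element of $G_1$ fixes an edge in the last splitting, so $\gamma\in G_2$. Malnormality gives $\gamma\in G_1$. The edge groups in Step 1 are cyclic, so $\gamma\in C_0*\langle q\rangle$. Finally $\gamma\in C_0$, since $C_0$ is a free factor of this group. This proves (1).

**Step 4: the relation module.** Let $\mathcal E_j$ consist of the relators of $B_j$ and the six relators that glue $B_j$ to $G_2$. By (G2), the only new module relations are
$$\bar\sigma_j=\sum_{e\in\mathcal E_j}\lambda_e\,\bar e\qquad(1\le j\le n).\tag{6.1}$$
The coefficients $\lambda_e$ lie in $\mathbb ZB_j$. Apart from zeros, they are the element $\gamma_1-\gamma_2$ of Lemma 4.3 and the images under $\iota_B\varphi$ of the six Fox derivatives of $w_0$. Eliminating the $\bar\sigma_j$ shows that $M$ is free on the classes of $\mathcal R\cup\bigcup_j\mathcal E_j$.

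Call the generators of $F_1$ *old* and the others *new*. For $r\in\mathcal R$, the vector $dr$ has only old coordinates. Every word $e\in\mathcal E_j$ lies in the normal closure of $E$ and the new generators. Since $d(E)=0$ and $\rho$ is trivial on $E$ and on the new generators, $de$ has only new coordinates. Together with (∗), this has two consequences:

- The space $\mathbb C\,d(R)$ meets the coordinate subspace of $C_k$ trivially. This proves (2).
- Every element of $Z(A_k)$ has zero $\mathcal R$-coordinates.

**Step 5: the endomorphism.** The Fox derivatives of $w_0$ generate the augmentation ideal of $\mathbb ZC_0$ as a right ideal. Indeed, they lie in that ideal, and the quotient by the right ideal they generate is $H^2(C_0;\mathbb ZC_0)\cong\mathbb Z$.

By Lemma 4.3(2), the coefficients in (6.1) therefore generate the whole augmentation ideal $I_j$ of $\mathbb ZB_j$ as a right ideal. Since $B_j$ is perfect,
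$$I_j=I_j^2=\sum_{e\in\mathcal E_j}\lambda_eI_j .$$
Choose $\Lambda_{ee'}\in I_j$ with $\lambda_{e'}=\sum_e\lambda_e\Lambda_{ee'}$. Define $\pi$ on the basis of $M$ by
$$\pi(\bar r)=0\quad(r\in\mathcal R),\qquad \pi(\bar e)=\bar e-\sum_{e'\in\mathcal E_j}\Lambda_{ee'}\,\bar e'\quad(e\in\mathcal E_j).$$
By (6.1), $\pi(\bar\sigma_j)=0$ for every $j$. Hence $\pi(\bar z)=0$, and so $\pi(\bar w_k)=0$.

On the other hand, $\rho(I_j)=0$, so $\mathcal O\otimes\pi$ fixes each $1\otimes\bar e$. By Step 4, it fixes $Z(A_k)$ pointwise. ∎

## 7. Leaves

Give the group $H$ of Lemma 4.2 the character $\rho(u)=-1$, $\rho(v)=1$.

**Proposition 7.1.** *There is a good group $A$, with a model and a character $\rho$, that contains $H,C_0,C_2,C_3$ with their given characters. There are also finitely many homomorphisms $\iota_\ell$ of free groups, inducing character-preserving embeddings $C_{k(\ell)}\to A$ with images $L_\ell$.*

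*Call the $C_k$ roots and the $L_\ell$ leaves, call $k(\ell)$ the type of $L_\ell$, and put $\sigma_\ell=\iota_\ell(w_{k(\ell)})$. Then:*

1. *The relation module is $Q\oplus\bigoplus_\ell\mathbb ZA\,\bar\sigma_\ell$, where the displayed cyclic summands are free. The module $Q$ is projective and contains $\bar w_0,\bar w_2,\bar w_3$.*
2. *The map $\bigoplus_\ell H_2(L_\ell;\rho)\to H_2(A;\rho)$ is onto.*
3. *The inclusion of each root is zero on $H_2(-;\rho)$ and injective on $H_1(-;\rho)$.*
4. *Roots and leaves are quasiconvex. Leaves meet conjugates of roots trivially. The root $C_0$ is separated.*
5. *Unless $\ell=\ell'$ and $\gamma\in L_\ell$, the intersection $L_\ell\cap\gamma L_{\ell'}\gamma^{-1}$ has infinite index in $L_\ell$. It is then trivial if either leaf has nonzero type.*

*Proof.* **Step 1: split off the cycles.** Put $G=A_0*A_2*A_3*H$. Its character is onto $\mu$, and its relation module $M$ is free. Take the direct sum of the endomorphisms from Proposition 6.1 and the identity on the summand belonging to $H$. This gives an endomorphism $\pi$ of $M$ that kills each $\bar w_k$ and induces the identity on $Z(G)$.

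The image of $d$ is a free $\mathcal O$-module, so $Z(G)$ is a free direct summand of $\mathcal O\otimes M$. Choose a basis of $Z(G)$, of size $m$ say. Choose also a map $\mathcal O\otimes M\to\mathcal O^m$ taking this basis to the standard one. Since $\mathbb ZG\to\mathcal O$ is onto and $M$ is free, we can lift these choices to elements $\xi_i\in M$ and a map $\psi:M\to\mathbb ZG^m$. Writing $\varepsilon_i$ for the standard basis of $\mathbb ZG^m$, we have
$$\psi\pi(\xi_i)=\varepsilon_i+\eta_i,\qquad \rho(\eta_i)=0 .$$

Enlarge the model by $m$ new generators, each killed by a new 2-cell. The relation module becomes $M^+=M\oplus\mathbb ZG^m$, and $Z(G)$ is unchanged. The homomorphism
$$M^+\to\mathbb ZG^m,\qquad(\xi,\eta)\longmapsto\psi\pi(\xi)+\eta$$
kills each $\bar w_k$ and sends $(\xi_i,-\eta_i)$ to $\varepsilon_i$. Let $Q_0$ be its kernel, and represent $(\xi_i,-\eta_i)$ by a word $z_i$. Then
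$$M^+=Q_0\oplus\bigoplus_i\mathbb ZG\,\bar z_i,\qquad \bar w_k\in Q_0.\tag{7.1}$$
The images of the $\bar z_i$ form a basis of $Z(G)$. In particular, $dz_i=0$, and $d$ is injective on $\mathcal O\otimes Q_0$.

**Step 2: leaves of types 2 and 3.** Let $E$ denote the kernel of $\rho$ on the free group of the current model. By Lemma 5.2,
$$z_i\equiv\prod_{l\in J_i}y_l^{\pm p_l}\pmod{[E,E]},\qquad \rho(y_l)=\zeta^{6/p_l},$$
where we take the finite index sets $J_i$ to be disjoint.

For each $l$, adjoin free generators $\theta_l,\theta'_l$ with character 1, and call the resulting group $G_0$. Put $s_l=y_l[\theta_l,\theta_l']$. The congruences remain true with $s_l$ in place of $y_l$. Retracting to the new free factor shows that the $\langle s_l\rangle$ are pairwise nonconjugate maximal cyclic subgroups, and that they meet conjugates of $G$ trivially.

Attach a handle $D_l$ along $s_l^{p_l}$ for each $l$, with character 1, to obtain a good group $G'$. Put
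$$L_l=\langle s_l,D_l\rangle\cong C_{p_l},\qquad \sigma_l=\delta_l\,s_l^{-p_l}.$$
The $L_l$ are quasiconvex. By (†), they meet conjugates of $G$ trivially, and $G$ is malnormal in $G'$.

We claim that the $L_l$ form a malnormal family. Suppose that $1\ne x\in L_l\cap\gamma L_{l'}\gamma^{-1}$, and compare the subtrees $T_{L_l}$ and $\gamma T_{L_{l'}}$.

- If they are disjoint, then $x$ fixes the shortest path between them. Its endpoints are not handle vertices, so it passes through a handle vertex. This contradicts $x\ne1$.
- If they share a handle vertex, then $l=l'$ and $\gamma\in L_l$.
- Otherwise they share exactly one vertex. Changing $\gamma$ within its double coset, we may assume that this vertex is $o$ and that $\gamma\in G_0$. Then $\langle s_l\rangle\cap\gamma\langle s_{l'}\rangle\gamma^{-1}\neq1$, so again $l=l'$ and $\gamma\in L_l$.

This proves the claim.

With the same signs as above, put $z_i'=z_i\prod_{l\in J_i}\sigma_l^{\pm1}$. Then $z_i'$ is trivial in $G'$ and lies in $[E,E]$. By (7.1) and (G1), the relation module of $G'$ is the direct sum of $Q_0^{G'}$ and the free module on the $\bar z_i'$ and the $\bar\sigma_l$.

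**Step 3: leaves of type 0.** Apply Lemma 5.1 to $G'$ and the $z_i'$, and call the result $A$. The leaves are the $L_l$ and the new surface groups $\Sigma_{ij}$. Lemma 5.1(2) gives (1), with $Q=Q_0^A$.

Each leaf relator satisfies $d\sigma_\ell=0$, while $d$ is injective on $\mathcal O\otimes Q=\mathcal O\otimes Q_0$. This proves (2). It also shows that Steps 2 and 3 do not enlarge the image of $d$. Hence $H_1(G;\rho)\to H_1(A;\rho)$ is injective. Inclusions of free factors are injective on $H_1(-;\rho)$ as well, so Proposition 6.1 gives (3).

Finally, each inclusion in $A_k\le G\le G'\le A$ is malnormal and quasiconvex. Parts (4) and (5) now follow from Proposition 6.1(1), Step 2 and Lemma 5.1(1). ∎

## 8. Proofs of the main results

### The group $\Gamma$

Consider the following subgroups of $C_0$:

- the preimages under $\iota_\ell$ of the intersections in Proposition 7.1(5), for leaves of type 0;
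- the intersections $C_0\cap\gamma C_0\gamma^{-1}$ with $\gamma\in A\setminus C_0$.

By (H4), they are represented up to conjugacy by a finite set $\mathcal U$ of finitely generated infinite-index subgroups. Let $\varphi$ be given by Lemma 2.1 for this set.

For leaves of type 0, put $\varphi_\ell=\varphi^{n_\ell}$, where the $n_\ell$ are distinct positive integers. For the other leaves, put $\varphi_\ell=\mathrm{id}$. Define
$$\Gamma=\big\langle A,\ t_\ell\ \big|\ t_\ell\,\varphi_\ell(x)\,t_\ell^{-1}=\iota_\ell(x)\ \text{ for all }\ell\text{ and all }x\in C_{k(\ell)}\big\rangle.$$
The character extends to $\Gamma$ by $\rho(t_\ell)=1$.

### $\Gamma$ is good

Every edge of the Bass–Serre tree has a root end and a leaf end. Suppose that $x\ne1$ fixes a reduced path of five edges.

By Proposition 7.1(4), a root end cannot meet a leaf end at an interior vertex of the path. So the interior vertices alternate between those where two root ends meet and those where two leaf ends meet. Some vertex of the first kind lies between two vertices of the second kind. By Proposition 7.1(5), both edges of the path at that vertex have type 0.

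After conjugation, these two edges correspond to pairs $(\ell,C_0)$ and $(\ell',\gamma C_0)$ with $\gamma\in A$, and $x\in C_0$. The leaf end of the first edge shows that $x$ is conjugate in $C_0$ into $\varphi^{n_\ell}(U)$ for some $U\in\mathcal U$. There are two cases.

- If $\gamma\notin C_0$, then $x\in C_0\cap\gamma C_0\gamma^{-1}$ is also conjugate into a member of $\mathcal U$.
- If $\gamma\in C_0$, then $\ell\ne\ell'$, and $x$ is also conjugate into $\varphi^{n_{\ell'}}(U')$ for some $U'\in\mathcal U$.

Both cases contradict Lemma 2.1. The splitting is therefore acylindrical, and $\Gamma$ is good by (H2).

### $\Gamma$ has cohomological dimension 2

By (G2), $\Gamma$ has a finite 3-dimensional model. Its relation module is the quotient of
$$Q^\Gamma\oplus\bigoplus_\ell\mathbb Z\Gamma\,\bar\sigma_\ell\oplus\bigoplus_{\ell,x}\mathbb Z\Gamma\,\bar e_{\ell,x}$$
by the relations
$$\bar\sigma_\ell=t_\ell\,\bar w_{k(\ell)}-\sum_x\iota_\ell\Big(\frac{\partial w_{k(\ell)}}{\partial x}\Big)\bar e_{\ell,x}.$$
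Here we have used that $\varphi_\ell$ fixes the word $w_{k(\ell)}$.

Since every $\bar w_k$ lies in $Q$, the right-hand sides have no $\bar\sigma$-components. The relations simply eliminate the free generators $\bar\sigma_\ell$. Hence the relation module is the direct sum of $Q^\Gamma$ and a free module, so it is projective. Thus $\operatorname{cd}\Gamma\le2$. Equality holds because $\Gamma$ contains a closed surface group.

### $\Gamma$ has geometric dimension 3

Let $F(t_\ell)$ be the free group on the stable letters. The kernel of $\Gamma\to F(t_\ell)$ is a tree of groups over the Cayley tree of $F(t_\ell)$. The vertex $\mathbf t$ has group $\mathbf tA\mathbf t^{-1}$. Let $S\le\Gamma$ be the fundamental group of the subtree of groups spanned by the positive words, including the empty word.

This subtree is rooted. The edge from $\mathbf t$ to $\mathbf tt_\ell$ identifies the leaf $L_\ell$ of the parent with a root of the child. Every leaf at every vertex is used, and each vertex other than the initial one has exactly one incoming edge.

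The Mayer–Vietoris sequence, with coefficients twisted by $\rho$, is
$$\bigoplus_{e}H_2(S_e)\xrightarrow{\ \alpha_2\ }\bigoplus_vH_2(S_v)\longrightarrow H_2(S)\longrightarrow\bigoplus_eH_1(S_e)\xrightarrow{\ \alpha_1\ }\bigoplus_vH_1(S_v).$$

The map $\alpha_2$ is onto. Each edge contributes zero at its child by Proposition 7.1(3), and the outgoing edges at a vertex span its second homology by Proposition 7.1(2).

The map $\alpha_1$ is injective. Given a nonzero element of its domain, choose an edge $e$ of greatest depth in the support. At the child vertex of $e$, only $e$ contributes to the image. That contribution is nonzero by Proposition 7.1(3).

Hence $H_2(S;\rho)=0$. But $S$ contains the finitely presented group $H$, which has finite abelianization and on which $\rho$ is nontrivial. By Proposition 3.1, $S$ has no 2-dimensional classifying space. A 2-dimensional $K(\Gamma,1)$ would have such a space as a cover, so none exists. This proves Theorem A. ∎

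### Proof of Corollary B

(1) Let $X$ be the model of $\Gamma$. Its universal cover is contractible, and $H^3(X;-)=0$ for all local coefficients. So $X$ satisfies D(2). By Theorem A, it is not homotopy equivalent to a 2-complex.

(2) The sequence $0\to C_3(\widetilde X)\to C_2(\widetilde X)\to M\to0$ splits, so $M$ is stably free. After adding redundant generators, we obtain a finite presentation $F/R$ with $R_{ab}\cong\mathbb Z\Gamma^m$.

Suppose that $m$ elements normally generate $R$, and let $Y$ be the resulting presentation complex. Then $\pi_2Y$ is the kernel of a surjection $\mathbb Z\Gamma^m\to\mathbb Z\Gamma^m$. By Kaplansky's theorem in characteristic zero, such a surjection is injective. So $Y$ is aspherical, contradicting Theorem A.

(3) The statements about $\operatorname{Diff}\Phi$ and $D^n$ follow from Paoli's isomorphisms quoted in §1. A free crossed module over a free group has the form $\pi_2(Y,Y^{(1)})\to\pi_1(Y^{(1)})$ for a 2-complex $Y$. If it were weakly equivalent to $\Phi$, then $\pi_1Y\cong\Gamma$ and $\pi_2Y=0$. This again contradicts Theorem A.

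(4) Higman's four-generator group has a finite aspherical presentation and no nontrivial finite quotient. For each nontrivial generator of $\Gamma$, amalgamate a copy of Higman's group with $\Gamma$ along the cyclic subgroup it generates. By (G1), the resulting group has a model with projective relation module. It contains $\Gamma$, so it has cohomological dimension 2 and geometric dimension 3. It is generated by the copies of Higman's group, so it has no proper subgroup of finite index. ∎

The argument does not decide whether the hyperbolic group $\Gamma$ has a finite-index subgroup of geometric dimension 2. Nor does it decide Whitehead's asphericity conjecture.
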